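# Online strip packing and online bin packing with asymptotic ratio 25/16

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\eta>0$ we give a deterministic online strip packing algorithm with asymptotic competitive ratio at most $25/16+\eta=1.5625+\eta$. This improves the bound $1.58889$ of Han, Iwama, Ye and Zhang. It also improves the best known bound, about $1.5782$, for the special case of classical online bin packing. We further raise the lower bound for online strip packing from $1.54278$ to $280/181>1.54696$. The proofs are self-contained and can be checked by hand.

## 1. Introduction

In online strip packing, rectangles of width and height at most 1 arrive one at a time. Each must be placed irrevocably, without rotation or overlap, in a strip of width 1. The goal is to minimize the height used. Online bin packing is the case in which all heights equal 1.

The *asymptotic ratio* of an algorithm is the infimum of all $R$ such that $\mathrm{ALG}\le R\cdot\mathrm{OPT}+O(1)$ on all inputs. Let $R_{\rm strip}$ and $R_{\rm bin}$ be the infima of this ratio over deterministic online algorithms for the two problems.

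### Previous results

**Strip packing.** Han, Iwama, Ye and Zhang [4] showed that Super Harmonic bin packing algorithms can be transferred to strip packing. With Seiden's Harmonic++ [9], this gives $R_{\rm strip}\le1.58889$. Heydrich and van Stee [5] later obtained $1.5884$ within the Super Harmonic framework. No algorithm in that framework beats $19/12\approx1.58333$ [8, 9].

**Bin packing.** Heydrich and van Stee [5] reached $1.5813$ by using exact item sizes, and proved a lower bound of $1.5762$ for their extended framework. Balogh, Békési, Dósa, Epstein and Levin [2] reached $1.57829$ with Advanced Harmonic. A recent preprint of Martin [7] retunes that algorithm to $1.5782147\ldots$. These upper bounds are computer-assisted.

**Lower bounds.** The best lower bound we know of for either problem is $1.54278$, proved for bin packing by Balogh et al. [3].

### New results

**Theorem 1.** For every $\eta>0$ there is a deterministic online strip packing algorithm with
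$$\mathrm{ALG}\le\left(\tfrac{25}{16}+\eta\right)\mathrm{OPT}+O_\eta(1).$$
The same holds for online bin packing.

**Theorem 2.** Every deterministic online strip packing algorithm has asymptotic ratio at least $280/181$.

| | Previous interval | New interval |
|---|---|---|
| $R_{\rm strip}$ | $[1.54278,\ 1.5884]$ | $[\mathbf{1.54696},\ \mathbf{1.5625}]$ |
| $R_{\rm bin}$ | $[1.54278,\ 1.57822]$ | $[1.54278,\ \mathbf{1.5625}]$ |

### Ideas and credit

We use weight functions [10] and the red/blue scheme of [6, 8, 9]. From [2] we take containers and the analysis by a threshold separating matched from unmatched containers. To pass from bins to strips we use the slips of [4] and the shelves of [1]. The upper bound has two new ingredients.

1. **Credit and gaps.** An item slightly larger than $1/3$ can be paired with a similar item, or left alone to wait for a large one. We let the small items decide how often each happens. Small items that arrive first earn credit, which allows more medium items to be left alone. Medium items that arrive without credit reserve gaps, which later small items fill for free. Unused gaps and a large unused credit never coexist.
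2. **Levels.** Most large items refuse to share a bin with a narrow container. This keeps them available for wider containers.

The lower bound uses the branching input of [3]. The new step replaces its adaptive items by very flat rectangles, so that the oversized ones have negligible total height.

## 2. The one-dimensional algorithm

In Sections 2–4 we scale widths so that **bins and the strip have width 192**. Note that $300/192=25/16$. The size classes are as follows.

| $T$ | $S_6$ | $S_5$ | $S_4$ | $S_3$ | $M$ (medium) | $L$ (large) |
|---|---|---|---|---|---|---|
| $(0,\frac{192}7]$ | $(\frac{192}7,32]$ | $(32,38.4]$ | $(38.4,48]$ | $(48,64]$ | $(64,96]$ | $(96,192]$ |

A *pattern* is a finite multiset of positive reals with sum at most 192. A function $w:(0,192]\to\mathbb R_{\ge0}$ is *good* if:

- **(G1)** it is affine with slope in $[0,2]$ on every interval $(\frac{i-1}{140},\frac i{140}]$, $i\in\mathbb N$, of its domain, and $w(s)/s$ is constant on $T$;
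- **(G2)** every pattern has total weight at most 300.

**Proposition 3.** Let $\mathcal T\subset(0,192]$ be a finite set of rationals, called *types*. There is an online bin packing algorithm for items with sizes in $\mathcal T$ with the following property. For every input $s_1,\dots,s_n$ there is a good function $w$ such that the number of bins opened is at most
$$\frac1{192}\sum_{i=1}^n w(s_i)+O_{\mathcal T}(1).$$

We describe the algorithm in this section and analyze it in Section 3.

### 2.1 Containers

A *container* of type $s$ is a row of *slots* of width $s$, each able to hold one item of size $s$. Its width is the total width of its slots. Each container is red or blue.

A red container has *level* 1, 2 or 3 according as its width lies in
$$(0,51.5],\qquad(51.5,57],\qquad(64,84].$$
No other red widths will occur. A blue container is either given a level in $\{1,2,3\}$ or declared *reserved*.

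A red container and an unreserved blue container are *compatible* if their widths sum to at most 192 and
$$\text{level of the blue container}\ \le\ \text{level of the red container}.$$

Each container is put into a bin when it is created. If some bin holds only one container and that container is compatible with the new one, the new container joins it. The two are then *matched*. Otherwise the new container opens a new bin. Blue containers are aligned left and red containers right.

A reserved container always opens its own bin. The rest of that bin is a *gap*, which is initially *free*.

### 2.2 Recipes

Write $z_+=\max(z,0)$, and define the nondecreasing function
$$
b(s)=\begin{cases}
s,& s\le 192/7,\\
s+1,&192/7<s\le48,\\
s+11,&48<s\le480/7,\\
\min(s+12,96),&480/7<s\le96,\\
192,&s>96.
\end{cases}
$$

A *recipe* lists the containers created per 192 items of type $s$. The counts may be fractional and will be scaled to integers. Blue containers have level 1 unless stated otherwise.

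- **$s\in T$.** Use $b(s)$ blue containers with $\lfloor192/s\rfloor$ slots, and $9s/16$ red containers with $\lfloor51.5/s\rfloor$ slots.
- **$s\in S_k$, $k\in\{4,5,6\}$.** Put
$$p(s)=\left(192-(k-1)(s+1)-\tfrac{25}{16}s\right)_+.$$
Use $b(s)$ blue containers with $k$ slots, $p(s)$ red containers with two slots, and $9s/16-1-p(s)$ red containers with one slot.
- **$s\in S_3$.** Use $b(s)$ blue containers with three slots, and $(159-3s)_+$ red containers with one slot.
- **$s\in M$, standard recipe.** Use $b(s)$ blue containers with two slots, of which 17 have level 1 and the rest have level 2. Use $192-2b(s)$ red containers with one slot.
- **$s\in(64,73]$, cautious recipe.** Use 85 blue containers with two slots, of which 21 have level 1 and 64 are reserved. Use 22 red containers with one slot.
- **$s\in L$.** Use 192 blue containers with one slot. Of these, 42 have level 1, 42 have level 2, and 108 have level 3.

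Types in $(64,73]$ thus have two recipes. Substituting in the definition of $p$ gives the following table.

| Class | $p(s)$ | Upper bound on $p(s)$ | Width $2s$ when $p(s)>0$ | Level |
|---|---|---|---|---|
| $S_6$ | $(187-105s/16)_+$ | $7$ | in $(54,57)$ | 2 |
| $S_5$ | $(188-89s/16)_+$ | $10$ | in $(64,68)$ | 3 |
| $S_4$ | $(189-73s/16)_+$ | $13.8$ | in $(76,84)$ | 3 |

All other red containers of types $s\le48$ have level 1. Red containers of class $S_3$ exist only for $s<53$. They have level 1 if $s\le51.5$; otherwise they have level 2 and their count is at most $4.5$. Medium red containers exist only for $s<84$ and have level 3.

**Lemma 4.** Every recipe has nonnegative counts and at least 192 slots. For $s\le64$ it has at most $25s/16$ containers.

*Proof.* For $s\in T$ there are exactly $25s/16$ containers. If $\lfloor51.5/s\rfloor\ge2$, the number of slots is at least $s\lfloor192/s\rfloor+9s/8>192$. Otherwise $s>25.75$ and $\lfloor192/s\rfloor=7$, so there are $121s/16>192$ slots.

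For $s\in S_k$ with $k\in\{4,5,6\}$, we have $9s/16>15>1+p(s)$, so the counts are nonnegative. There are exactly $25s/16$ containers. The number of slots is $(k-1)(s+1)+p(s)+25s/16\ge192$.

For $s\in S_3$ there are $3s+33+(159-3s)_+\ge192$ slots. The number of containers is $\max(s+11,170-2s)$, which is at most $25s/16$ because $s>48$.

For medium types, $75<b(s)\le96$, so the counts are nonnegative. All medium and large recipes have exactly 192 slots. ∎

### 2.3 Processing an item

Fix a positive integer $N$ such that $N$ times every count, in every recipe for a type in $\mathcal T$, is an integer. To *start a batch* is to create the containers of a recipe with all counts multiplied by $N$. Exactly $192N$ of their slots are made available. Surplus slots are ignored from then on, although they still contribute to container widths.

The algorithm keeps a credit $Z$, initially 0. An item of type $s$ goes into a vacant slot of type $s$. If there is none, slots are first created by the applicable rule below.

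1. **$s\le32$.** If there is a free gap, say of width $g$, divide it into $\lfloor g/s\rfloor$ slots of type $s$. It is then no longer free. Otherwise start a batch and increase $Z$ by $N\,(b(s)-23s/32)$.
2. **$64<s\le73$.** If $Z\ge10N$, start a standard batch and decrease $Z$ by $N\,(85-b(s))$. Otherwise start a cautious batch.
3. **All other $s$.** Start a batch with the unique recipe for $s$.

Every gap has width at least $192-2\cdot73=46$, so rule 1 always creates a slot. In rule 2 we have $0\le85-b(s)\le10$, so $Z\ge0$ at all times.

Gaps are created only when $Z<10N$, and $Z$ increases only when there is no free gap. Hence, at all times,
$$\text{if there is a free gap, then }Z<10N.\tag{1}$$

## 3. Proof of Proposition 3

Consider the final state. Give a slot of type $s$ the weight $w(s)$. Slots of a type are created only when none is vacant, so $O_{\mathcal T}(1)$ slots are vacant. A good function is bounded by 300. It therefore suffices to find a good $w$ such that
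$$\#\text{bins}\le\frac{\text{total weight of all slots}}{192}+O_{\mathcal T}(1).\tag{2}$$
The slots of one batch of type $s$ contribute $Nw(s)$ to the right side.

Every function below satisfies (G1) by inspection, so we verify only (2) and (G2). The *excess* of an item of size $s$ is $w(s)-s$. If a pattern contains a large item, its other items form the *remainder*, which has total size less than 96. Two copies of a remainder form a pattern, which gives:

> **Doubling.** If all patterns without a large item weigh at most 300, then every remainder weighs at most 150.

Suppose first that some red container is unmatched. Let $x$ be the least width of an unmatched red container, and let $\ell$ be its level. Two compatible containers cannot both be unmatched, since the later one would not have opened a new bin. Consequently:

> **(F)** Every red container of width less than $x$ is matched. Every blue container of level at most $\ell$ and width at most $192-x$ is matched.

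Cases 1–4 cover all possible values of $x$. In each we assign nonnegative *charges* to containers so that every bin has total charge at least 1. Containers not mentioned have charge 1. The charge of a recipe is the total charge of its containers. Inequality (2) follows if every recipe of type $s$ has charge at most $w(s)$.

### Case 1: $x\le51.5$

Give charge 0 to blue containers of level 1 and width at most $140.5$. By (F), each is matched to a red container, which has charge 1.

Take $w(s)=25s/16$, which satisfies (G2). We bound the recipe charges.

- For $s\le64$, apply Lemma 4.
- For $64<s\le70.25$, a recipe has at most 117 containers, at least 17 of which have charge 0. Its charge is at most $100\le w(s)$.
- For $70.25<s\le96$, the charge is at most $\max(107,192-b(s))\le109.75\le w(s)$.
- For $96<s\le140.5$, the charge is $150\le w(s)$.
- For $s>140.5$, the charge is $192\le w(s)$.

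### Case 2: $51.5<x\le57$

Give charge 0 to red containers of level 1, and to blue containers of level 2 and width at most 135. Both kinds are matched by (F), and they are incompatible with each other. So every bin has charge at least 1.

Define $w$ by the table.

| $T$ | $S_6$ | $S_5$ | $S_4$ | $S_3$ | $M$ | $L$ |
|---|---|---|---|---|---|---|
| $s$ | $s+8$ | $s+11$ | $s+15$ | $s+16$ | $s+43$ if $s\le67.5$; else $s+46$ | $150$ if $s\le135$; else $192$ |

**Recipes.** The charge is $s$ on $T$, is $s+1+p(s)$ on $S_6\cup S_5\cup S_4$, and is at most $s+15.5$ on $S_3$. A cautious recipe has charge $107\le s+43$.

A standard medium recipe with $s\le67.5$ has charge $17+192-2b(s)\le59$. One with $s>67.5$ has charge $192-b(s)\le113.5\le s+46$. On $L$ the charge equals $w(s)$.

**Patterns without a large item.** It suffices to bound the total excess by 108. An item of size $s\le64$ has excess at most $0.4s$. With at most one medium item, the total excess is therefore at most
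$$\max(0.4\cdot192,\ 46+0.4\cdot128)<108.$$

With two medium items, the other items have total size less than 64. There are three possibilities for those outside $T$: at most one item, two $S_6$ items, or one $S_6$ item and one $S_5$ item. In the first two the total excess is at most $46+46+16=108$. In the third, the medium items have total size less than 133, so one has size at most $67.5$. The total excess is then at most $43+46+8+11=108$.

**Patterns with a large item.** If it has weight 150, apply doubling. Otherwise the remainder has size less than 57 and weight at most $1.4\cdot57<108$.

### Case 3: $64<x\le74$

Let $y$ be the multiple of $1/2$ with $y<x\le y+1/2$, and put $\lambda=7/18$. Assign charge

- $0$ to red containers of levels 1 and 2;
- $\lambda$ to red containers of level 3 and width at most $y$;
- $1-\lambda$ to blue containers of level 3 and width at most $191.5-y$.

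All these containers are matched by (F). The partner of a level-3 blue container has level 3, and hence charge at least $\lambda$. So every bin has charge at least 1.

Define $w$ by the table.

| $T\cup S_3$ | $S_6\cup S_5$ | $S_4$ | $M$ | $L$ |
|---|---|---|---|---|
| $\frac{41}{32}s$ | $\frac{41}{32}s+2$ | $\frac{41}{32}s+4$ | $94$ if $s\le y$; else $107$ | $150$ if $s\le191.5-y$; else $192$ |

**Recipes.** Let $\Delta Z$ be the change in credit caused by a batch. These changes sum to $Z\ge0$. So for (2) it suffices to show that the *adjusted charge*, meaning the recipe's charge plus $\Delta Z/N$, is at most $w(s)$.

On $T\cup S_6$ the adjusted charge is $2b(s)-23s/32=w(s)$. On $S_5$, $S_4$ and $S_3$ it is at most $s+11$, $s+14.8$ and $s+11$, respectively. These are at most $w(s)$, because $9s/32$ is at least $9$, $10.8$ and $13.5$ on these classes. On $L$ it equals $w(s)$, since $192-108\lambda=150$.

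For medium $s$, put $\mu=\lambda$ if $s\le y$ and $\mu=1$ otherwise. This is the charge of a red container of type $s$.

- A cautious batch has adjusted charge $85+22\mu\le w(s)$.
- A standard batch with $s\le73$ has adjusted charge
$$b(s)+\mu(192-2b(s))-(85-b(s))=85+22\mu-2(1-\mu)(85-b(s))\le w(s).$$
- If $s>73$ and $\mu=1$, the adjusted charge is $192-b(s)\le107$.
- If $s>73$ and $\mu=\lambda$, then $b(s)\le86$. As $\lambda<1/2$, the adjusted charge is at most $86+20\lambda<94$.

**Patterns without a large item.** For $s\le64$ we have $w(s)\le1.4s$. With at most one medium item, the weight is at most
$$\max(1.4\cdot192,\ 107+1.4\cdot128)<300.$$

With two medium items, the others have total size less than 64. At most two of them lie in $S_6\cup S_5\cup S_4$, and if there are two, neither lies in $S_4$. The weight is therefore at most
$$2\cdot107+\tfrac{41}{32}\cdot64+4=300.$$

**Patterns with a large item.** If it has weight 150, apply doubling. Otherwise the remainder has size less than $y+1/2\le74$. Its weight is at most

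- $1.4\cdot74<108$, if it has no medium item;
- $94+1.4\cdot10=108$, if it has a medium item of size at most $y$;
- $107+1.4\cdot0.5<108$, if it has a medium item of size greater than $y$.

### Case 4: $74<x\le84$

Define $y$ as in Case 3, so that $74\le y\le83.5$. Put $\lambda=2/15$. Assign charge

- $0$ to red containers of level 1;
- $\lambda$ to red containers of level 2 or 3 and width at most $y$;
- $1-\lambda$ to blue containers of level 2 or 3 and width at most $191.5-y$.

All these containers are matched by (F). The partner of a blue container of level at least 2 has charge at least $\lambda$. So every bin has charge at least 1.

Define $w$ by the table.

| $T$ | $S_6\cup S_5$ | $S_4$ | $S_3$ | $M$ | $L$ |
|---|---|---|---|---|---|
| $s$ | $s+2.4$ | $s+3$ if $2s\le y$; else $53.2$ | $s+12$ | $s+24$ if $s\le y$; else $106$ | $172$ if $s\le191.5-y$; else $192$ |

**Recipes.** Here we use unadjusted charges.

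- On $T$ the charge is $s$.
- On $S_6\cup S_5$ it is at most $s+1+10\lambda<s+2.4$.
- On $S_4$ it is at most $s+1+13.8\lambda<s+3$ if $2s\le y$. In any case it is at most $s+1+p(s)=\max(s+1,190-57s/16)\le53.2$.
- On $S_3$ it is at most $s+11+4.5\lambda<s+12$.
- For medium $s\le y$, the cautious recipe has charge $85+22\lambda<88<s+24$. The standard recipe has charge at most $s+12+42\lambda<s+24$.
- For medium $s>y$, the charge is $192-b(s)\le106$.
- On $L$ it equals $w(s)$, since $192-150\lambda=172$.

**Patterns without a large item.** Every item has weight at most $1.5s$, so the total is at most 288.

**Patterns with a large item of weight 172.** It suffices to show that the remainder has excess at most 32, since $172+96+32=300$.

- A medium item of size greater than $y$ has excess at most 32. It leaves room less than 22, so the other items lie in $T$.
- A medium item of size at most $y$ leaves room less than 32. The total excess is at most $24+2.4$.
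- Without a medium item, at most three items lie outside $T$, and at most two lie in $S_4\cup S_3$. The total excess is at most $2\cdot14.8+2.4=32$.

**Patterns with a large item of weight 192.** The remainder has size less than $y+1/2\le84$. We must show that it weighs at most 108.

Suppose it contains a medium item larger than $y$, or two $S_4$ items larger than $y/2$. Its other items then have total size less than $1/2$, so its weight is at most $106.4+0.5<108$.

Otherwise we show that its excess is at most 24, which suffices. If it contains a medium item, that item has excess 24 and all others lie in $T$. If not, at most three items lie outside $T$. At most one of these has excess above 3, because an $S_3$ item together with another item of $S_4\cup S_3$ has size above 86. The total excess is then at most $14.8+3+3<24$.

### Case 5: no unmatched red container, and no free gap

The number of bins equals the number of blue containers. Take $w=b$.

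**Recipes.** Every batch that is not cautious has exactly $Nw(s)$ blue containers.

A cautious batch of type $s$ has $85N$ blue containers and $64N$ gaps of width $192-2s$. Each gap has been divided into slots. These cover at least half of it, since $u\lfloor g/u\rfloor\ge g/2$ whenever $0<u\le g$. As $b(u)\ge u$, the slots of the batch and of its gaps together contribute at least
$$N(s+11)+\frac{64N(96-s)}{192}=N\left(43+\frac{2s}3\right)\ge85N$$
to the right side of (2). This proves (2).

**Patterns.** Without a large item, the weight is at most $1.5\cdot192<300$. With a large item, it suffices to show that the remainder has excess at most 12.

- If it has a medium item larger than $480/7$, the others have total size less than $192/7$. The excess is at most 12.
- If it has any other medium item, at most one further item lies outside $T$, and that item is in $S_6$. The excess is at most $11+1$.
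- If it has an $S_3$ item, the others have total size less than 48, so at most one lies outside $T$. The excess is at most $11+1$.
- Otherwise at most three items lie outside $T$, each with excess 1.

### Case 6: no unmatched red container, and some free gap

Again the number of bins equals the number of blue containers. Take
$$w(s)=\begin{cases}23s/32,&s\le32,\\85,&64<s\le73,\\b(s),&\text{otherwise.}\end{cases}$$

**Recipes.** By the credit rules, every batch has exactly $Nw(s)+\Delta Z$ blue containers. The changes $\Delta Z$ sum to $Z$, and $Z<10N$ by (1). This proves (2).

**Patterns.** Without a large item, the weight is at most $1.5\cdot192<300$. If a remainder contains an item in $(64,73]$, its other items have total size less than 32, so it weighs at most $85+23=108$. On any other remainder we have $w\le b$, and the bound of Case 5 applies.

The six cases are exhaustive, so Proposition 3 is proved. ∎

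## 4. Proof of Theorem 1

Let $\varepsilon=1/(140K)$ for a large integer $K$, and put $c=1/\varepsilon$. Let $\mathcal T$ consist of the multiples of $\varepsilon^3$ in $(\varepsilon^2,192]$. It contains $\varepsilon$ and every multiple of $1/140$ in $(0,192]$.

**Wide rectangles.** A rectangle of width $u>\varepsilon^2$ gets the least type $s\ge u$. Rectangles of type $s$ are stacked in a *slip* of width $s$ and height $c$. When the next one does not fit, we close the slip and open another.

Each new slip is given, as an item of size $s$, to the algorithm of Proposition 3. Each bin opened by that algorithm is a new $192\times c$ section on top of the strip.

**Narrow rectangles.** If $u\le\varepsilon^2$, round the height up to the nearest number $(1-\varepsilon)^j$ with $j\ge0$ an integer. For each $j$, place these rectangles side by side in a *shelf* of width $\varepsilon$ and height $(1-\varepsilon)^j$. When the next one does not fit, close the shelf and open another. Each new shelf is packed as a wide rectangle of type $\varepsilon$.

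**Analysis.** Let the input rectangles have widths $u_i$ and heights $h_i$. Let $w$ be the good function that Proposition 3 provides for the sequence of slips.

Almost every horizontal line through an optimal packing meets rectangles whose widths form a pattern. Integrating over these lines gives
$$\sum_i h_iw(u_i)\le300\,\mathrm{OPT},\qquad\sum_i h_iu_i\le192\,\mathrm{OPT}.\tag{3}$$

For a wide rectangle of width $u$ and type $s$, (G1) gives
$$w(s)\le w(u)+2\varepsilon^3\le w(u)+2\varepsilon u.$$

At least a $(1-\varepsilon)^2$ fraction of the area of each closed shelf is used, and the open shelves have total height at most $1/\varepsilon$. Since $w(s)/s$ is constant on $T$,
$$w(\varepsilon)\cdot(\text{total shelf height})\le(1-\varepsilon)^{-2}\sum_{i\text{ narrow}}h_iw(u_i)+O_\varepsilon(1).$$

Every closed slip is filled to height at least $c-1=(1-\varepsilon)c$, and at most one slip per type is open. Combining these facts with (3),
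$$(1-\varepsilon)c\sum_{\text{slips}}w(s)\le(1-\varepsilon)^{-2}(300+384\varepsilon)\,\mathrm{OPT}+O_\varepsilon(1).$$

The height used is at most $c$ times the number of bins. Proposition 3 therefore yields
$$\mathrm{ALG}\le\frac{25/16+2\varepsilon}{(1-\varepsilon)^3}\,\mathrm{OPT}+O_\varepsilon(1).$$
Taking $K$ large proves the statement for strip packing.

For bin packing, present each item as a rectangle of height 1. If it is placed at heights $[a,a+1)$, assign it to the bin indexed by the unique integer in that interval. This is a feasible online packing with at most $\mathrm{ALG}+1$ bins. The optimal strip height is at most the optimal number of bins, so the same bound follows. ∎

## 5. Proof of Theorem 2

The strip now has width 1. We regard rectangles as occupying half-open vertical intervals, and "line" means horizontal line.

Suppose a deterministic algorithm satisfies $\mathrm{ALG}\le R\cdot\mathrm{OPT}+O(1)$. Fix $t\ge2$, put $\varepsilon=7^{-t}/(100t)$, and let $N$ be a large multiple of $6\cdot7^t$. Constants in $O(\cdot)$ do not depend on $N$. Divide the strip into *windows* $[i/N,(i+1)/N)$, for $i=0,1,\dots$.

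### The input

**Stages $j=t,t-1,\dots,2$.** Present $N$ rectangles of height 1 and width $7^{-j}+4\varepsilon$.

**Stage 1.** Present $n=N^3$ *flat* rectangles of height $N^{-2}$. Call a flat rectangle *marked* if its placement causes some window to contain, for the first time, a line meeting two flat rectangles.

The widths are chosen by binary search. Start with $\alpha=0$ and $\beta=2^n$. For each rectangle, put $e=(\alpha+\beta)/2$ and use width $1/7+\varepsilon4^{-e}$. If the rectangle becomes marked, set $\alpha=e$. Otherwise set $\beta=e$.

At the end $\beta-\alpha=1$. Put $\gamma=\varepsilon4^{-\beta}\le\varepsilon$. Unmarked flat rectangles have width at most $1/7+\gamma$, and marked ones have width at least $1/7+4\gamma$. Hence:

> **(W)** If a window contains a line meeting two flat rectangles, then it contains a line on which flat rectangles occupy width at least $2/7+4\gamma$.

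So far the optimum is $O(N)$, so the algorithm has used $O(N^2)$ windows. Each window causes at most one marking. Thus **the marked rectangles have total height $O(1)$**.

**Branches.** Put
$$H=\frac12+\frac\gamma2,\qquad P=\frac13+\frac\gamma2,\qquad Q=\frac5{14}-\frac{3\gamma}2.$$
There are three alternative continuations, all with rectangles of height 1:

1. $N/3$ rectangles of width $H$.
2. $N$ rectangles of width $P$, followed by $N$ of width $H$.
3. $7N/6$ rectangles of width $Q$, followed by $7N/6$ of width $H$.

The input may stop after any stage, or after any of the five groups in the branches.

### The optimum at each stop

Pack the marked rectangles separately, in height $O(1)$. Arrange the unmarked flat rectangles in at most $N$ stacks of height at most 1 and width at most $1/7+\gamma$. Treat these stacks as the rectangles of stage 1.

A *$j$-bundle* consists of one rectangle from each of the stages $t,\dots,j$, side by side. Its width is at most
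$$\sum_{i=j}^t7^{-i}+4t\varepsilon\le\frac{7^{1-j}}6-\varepsilon.$$
So after stage $j$ we have $\mathrm{OPT}\le7^{1-j}N/6+O(1)$.

For branch 3, call a stack, or a row of six 2-bundles, a *block*. There are at most $7N/6$ blocks, each of width at most $1/7+\gamma$. Rows of height 1 give the following bounds.

| Stop | Contents of a row | Bound on OPT, up to $O(1)$ |
|---|---|---|
| Branch 1 | $H$, three 1-bundles | $N/3$ |
| Branch 2, first group | $P,P$, two 1-bundles | $N/2$ |
| Branch 2, end | $H,P$, one 1-bundle | $N$ |
| Branch 3, first group | $Q,Q$, two blocks | $7N/12$ |
| Branch 3, end | $H,Q$, one block | $7N/6$ |

These five bounds sum to $43N/12$.

### An inequality for each line

Give a stage-$j$ rectangle the *value* $7^{1-j}$, which is less than seven times its width. For a line in the algorithm's packing, let $V$ be the total value of the stage rectangles it meets. Let $n_i$ be the number of branch-$i$ rectangles it meets when branch $i$ is played to the end. Then $V<7$, $n_1\le1$, and $n_2,n_3\le2$.

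Call a window *exceptional* if it contains the top or bottom edge of a branch-3 rectangle. There are $O(N)$ such windows, of total height $O(1)$.

For a line outside these windows, we claim that $V\ge2$ implies $n_3\le1$. Two branch-3 rectangles need width at least $5/7-3\gamma$. If the line meets a rectangle of some stage $j\ge2$, then width at least $2/7+4\varepsilon$ is already occupied, so they do not fit. Otherwise the line meets two flat rectangles. Two branch-3 rectangles on this line would span its whole window, contradicting (W).

Comparing widths also gives
$$V\ge3\Rightarrow n_2\le1,\qquad V\ge4\Rightarrow n_1=0,\qquad V\ge5\Rightarrow n_2=n_3=0.$$
So every line outside the exceptional windows satisfies
$$V+n_1+n_2+n_3<7.\tag{4}$$

Give multiplier 1 to the stop after stage 1 and to each of the five branch stops. Give multiplier $6\cdot7^{1-j}$ to the stop after stage $j\ge2$. We claim that each line outside the exceptional windows satisfies
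$$V+n_1+n_2+n_3\le\text{the sum of the multipliers of the stops at which the line is occupied}.\tag{5}$$

If the line is first occupied in stage $j$, the right side is
$$6+\sum_{i=2}^j6\cdot7^{1-i}=7-7^{1-j}.$$
The left side is an integer multiple of $7^{1-j}$, so (5) follows from (4).

If the line meets no stage rectangle, then $V=0$. Each $n_i$ is at most the number of stops of branch $i$ at which the line is occupied, because no line meets two rectangles of width $H$. This proves (5).

### Conclusion

Integrate (5) over all lines. The exceptional windows contribute an error of $O(1)$. At each stop, the occupied lines have measure at most $R\cdot\mathrm{OPT}+O(1)$. Therefore
$$N\left(\sum_{j=1}^t7^{1-j}+\frac13+2+\frac73\right)\le RN\left(\frac16+\sum_{j=2}^t49^{1-j}+\frac{43}{12}\right)+O(1).$$
Letting $N\to\infty$ and then $t\to\infty$ gives
$$R\ge\frac{7/6+14/3}{1/6+1/48+43/12}=\frac{280}{181}.\qquad∎$$
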